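\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\hh}{\mathfrak h}
\newcommand{\oo}{\mathsf o}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Large data scattering on metric cones]
{Large data scattering for the mass-critical, intercritical and energy-critical Schr\"odinger equations in a conical singular space}
\author{Claude}
\date{Autonomous unpublished manuscript}

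\begin{abstract}
We study the Schr\"odinger equation with nonlinearity $\pm|u|^pu$ for the operator $\LL=-\Delta_g+V_0r^{-2}$ on a metric cone $X=C(Y)$ of dimension $n\ge3$. The cross section $Y$ is any closed Riemannian manifold, and $V_0\in C^\infty(Y)$ is any real function with $-\Delta_Y+V_0+(n-2)^2/4>0$. In the defocusing case we prove global existence and scattering for all data: in $L^2$ if $p=4/n$, in $H^1$ if $4/n<p<4/(n-2)$, and in $\dot H^1$ if $p=4/(n-2)$. In the focusing mass-critical case we find the sharp mass threshold for scattering. The main tools are an inverse Strichartz theorem in $L^2(X)$, valid in the presence of conjugate points, and a description of all the ways in which a wave packet can refocus on a cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and Statement of Main Result}

The aim of this paper is to establish the large data scattering theory of the nonlinear Schr\"odinger equation on an arbitrary metric cone, for every power from the mass-critical to the energy-critical one.

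\subsection{The setting}
Let $(Y,g_Y)$ be a closed Riemannian manifold of dimension $n-1\ge2$. The cone over $Y$ is $X=(0,\infty)_r\times Y$ with the metric $g=dr^2+r^2g_Y$. Let $V=r^{-2}V_0(y)$ with $V_0$ smooth and real. We assume that the smallest eigenvalue $\nu_0^2$ of $-\Delta_Y+V_0+(n-2)^2/4$ is positive. Let $\LL$ be the Friedrichs extension of $-\Delta_g+V$ and put $U(t)=e^{-it\LL}$. By Hardy's inequality,
\[
\|f\|_{\dot H^1}:=\|\LL^{1/2}f\|_2\sim\|\nabla f\|_2+\|f/r\|_2 .
\]
We consider
\begin{equation}\label{nls}
i\partial_tu=\LL u+F(u),\qquad F(u)=\gamma|u|^pu,\qquad u(0)=u_0,
\end{equation}
where $\gamma=1$ (defocusing) or $\gamma=-1$ (focusing). The energy is
\[
E(u)=\tfrac12\|u\|_{\dot H^1}^2+\tfrac{\gamma}{p+2}\|u\|_{p+2}^{p+2}.
\]

\subsection{The large data problem}
Zhang and Zheng \cite{ZZ} proved the global Strichartz estimates for $U(t)$ and deduced scattering for the cubic equation with small $H^1$ data when $n=3$. They presented this as a first step toward a large data scattering theory on cones, which is the problem treated here.

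On $\R^n$ the defocusing theory is due to Ginibre and Velo \cite{GV} in the intercritical range, to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, Ryckman and Visan \cite{RV} and Visan \cite{Vi} at the energy-critical power, and to Dodson \cite{D1} at the mass-critical power. Dodson \cite{D2} also settled the focusing mass-critical problem. For the potential $a|x|^{-2}$ on $\R^n$, see \cite{ZZ14,KMVZ,LMM} for intercritical powers, \cite{KMVZZ} for the energy-critical power with $n=3$ and $a>-\frac14+\frac1{25}$, and the recent preprint \cite{MC} for the mass-critical power. All of these concern the flat cone.

Less is known in curved geometry. Energy-critical scattering holds on $\mathbb H^3$ \cite{IPS} and on small compact perturbations of $\R^3$ \cite{Jao}. Mass-critical scattering holds for radial data on $\mathbb H^3$ \cite{WY}. A general cone has large curvature of either sign and has conjugate points, and the $L^1\to L^\infty$ dispersive estimate can fail on it even when $V=0$ \cite{Ta,JZ}. We know of no earlier large data scattering theorem in this setting, for any power.

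\subsection{The main results}
Put
\[
p^*=\frac4{n-2},\qquad q_*=\frac{2(n+2)}n,\qquad 2^*=\frac{2n}{n-2},\qquad 2_*=\frac{2n}{n+2}.
\]
The data space $\HH$, the conserved quantity $\EE$ and the scattering norm $Z$ are as follows:
\[
\begin{array}{c|c|c|c}
&\HH&\EE(u)&Z(I)\\ \hline
p=4/n&L^2&\|u\|_2^2&L^{q_*}(I\times X)\\
4/n<p<p^*&H^1&\|u\|_2^2+E(u)&L^{q_*}(I\times X)\\
p=p^*&\dot H^1&E(u)&L^q(I;L^\rho(X))
\end{array}
\]
In the last line $\frac2q+\frac n\rho=\frac{n-2}2$, and $\rho>2^*$ is fixed close to $2^*$, depending on $\nu_0$. A \emph{solution} is a function $u\in C(I;\HH)$ that lies in $Z$ on compact subintervals and satisfies Duhamel's formula.

\begin{theorem}[Large data scattering]\label{thm:main}
Let $n\ge3$, $\gamma=1$ and $4/n\le p\le 4/(n-2)$. For every $u_0\in\HH$, equation \eqref{nls} has a unique global solution. It satisfies
\begin{equation}\label{bound}
\|u\|_{Z(\R)}\le C(\|u_0\|_\HH),
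\end{equation}
and there are $u_\pm\in\HH$ with $\|u(t)-U(t)u_\pm\|_\HH\to0$ as $t\to\pm\infty$.
\end{theorem}

For $\gamma=-1$ and $p=4/n$, let $M_*$ be the optimal constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{GN}
\frac1{q_*}\|f\|_{q_*}^{q_*}\le\frac12\Big(\frac{\|f\|_2^2}{M_*}\Big)^{2/n}\|f\|^2_{\dot H^1}.
\end{equation}
Concentrating $f$ at a point of $X$ shows that $0<M_*\le\|Q\|_2^2$, where $Q$ is the Euclidean ground state.

\begin{theorem}[Sharp focusing threshold]\label{thm:foc}
Let $n\ge3$, $\gamma=-1$ and $p=4/n$. The conclusions of Theorem \ref{thm:main} hold for every $u_0\in L^2(X)$ with $\|u_0\|_2^2<M_*$. For every $M>M_*$ there is a solution of mass less than $M$ that does not scatter.
\end{theorem}

\begin{remark}
The case $n=3$, $p=2$ removes the smallness assumption from the defocusing scattering result of \cite[Theorem 1.3]{ZZ}. The hypotheses on $Y$ and $V_0$ are exactly those of the linear theory, and the data have no symmetry.
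\end{remark}

\begin{remark}
For $p=p^*$ and small $\nu_0$, the customary $L^{2(n+2)/(n-2)}$ norm can be infinite for linear solutions \cite[Theorem 1.2]{ZZ}. This explains the choice of $\rho$.
\end{remark}

Let us outline the proof. We follow the scheme of Kenig and Merle \cite{KM}, and we use the Euclidean theorems as black boxes, as in \cite{IPS,KMVZZ}. There are four obstacles.

First, the $L^2$ profile decomposition on $\R^n$ \cite{BV} rests on the Fourier transform. Potentials were admitted in \cite{JKV}, but we need a variable metric. We find a time scale from the microlocal dispersive estimates of \cite{HZ,ZZ}, and then use local smoothing to reach a single semiclassical chart. There we apply Lee's bilinear estimate \cite{Lee} in the way of \cite{TVV,BS}.

Second, waves can refocus. A fast packet that passes the tip may split, and pieces of different packets may merge, so profiles are not orthogonal. We show that this is the only failure of orthogonality (Proposition \ref{prop:overlap}). The profiles then form two orthogonal families, one controlled by the initial data and the other by the final data. To exploit this we decompose the nonlinear solutions themselves.

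Third, some mass-critical profiles feel the curvature at every scale. They solve an equation with a time-dependent quadratic potential, to which Dodson's theorems do not apply. We exclude them by minimality.

Fourth, for small $\nu_0$ the nonlinearity has little spatial regularity at the tip. We use differences in time instead, an idea found in the local theories of \cite{Pe,NW}. It also gives a form of Dodson's long-time Strichartz estimate \cite{D1}, which we combine with a version of his virial argument \cite{D2}.

We write $A\lesssim B$ for $A\le CB$, and $\|\cdot\|_s$ for the norm of $L^s(X)$. A pair $(a,b)$ is admissible if $2\le a\le\infty$ and $\frac2a+\frac nb=\frac n2$. We put $S(I)=L^\infty(I;L^2)\cap L^2(I;L^{2^*})$ and
\[
\delta_hu(t)=u(t+h)-u(t),\qquad [u]_h(t)=\frac1h\int_t^{t+h}u(s)\,ds .
\]
The sign $\gamma=-1$ is allowed only for $p=4/n$.

Section \ref{sec:pre} contains the quoted results and the local theory. Section \ref{sec:frames} studies wave packets, and Section \ref{sec:inv} proves the inverse Strichartz theorem. In Section \ref{sec:min} we construct a minimal counterexample, and in Section \ref{sec:rigid} we show that it does not exist.

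\section{Preliminary: linear estimates and local theory}\label{sec:pre}

\subsection{Known results}
From \cite[Theorem 1.1, Corollaries 4.1 and 4.2]{ZZ} and scaling we have, for every admissible $(a,b)$ including the endpoint,
\begin{gather}
\|u\|_{S(I)}\lesssim\inf_{t\in I}\|u(t)\|_2+\|(i\partial_t-\LL)u\|_{L^{a'}(I;L^{b'})},\label{str}\\
\|r^{-1}U(t)f\|_{L^2(\R\times X)}+R^{-\frac12}\|\one_{r\le R}\LL^{\frac14}U(t)f\|_{L^2(\R\times X)}\lesssim\|f\|_2 .\label{smooth}
\end{gather}
Let $U^0(t)$ be the group for $V=0$. In the proof of \cite[Proposition 3.2]{ZZ} it is written as a finite sum of operators $U_j(t)$, uniformly bounded on $L^2$, with $\|U_j(t)U_j(s)^*\|_{L^1\to L^\infty}\lesssim|t-s|^{-n/2}$. Hence
\begin{equation}\label{TT}
\Big\|\int U^0(-t)G(t)\,dt\Big\|_2^2\lesssim\iint|t-s|^{-2/q_*}\|G(t)\|_{q_*'}\|G(s)\|_{q_*'}\,ds\,dt .
\end{equation}

With $\sigma=\max\{0,\frac{n-2}2-\nu_0\}$, Huang and Zhang \cite[Theorem 1.1]{HuZ} proved
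\begin{equation}\label{kernel}
|e^{-\tau\LL}(z,z')|\lesssim\min\{1,rr'/\tau\}^{-\sigma}\tau^{-n/2}e^{-d(z,z')^2/C\tau}.
\end{equation}
We fix $2^*<\rho_+<n/\sigma$, and take $\rho<\rho_+$. Then
\begin{equation}\label{heat}
\|e^{-\tau\LL}\|_{L^\alpha\to L^\beta}\lesssim\tau^{-\frac n2(\frac1\alpha-\frac1\beta)},\qquad\rho_+'\le\alpha\le\beta\le\rho_+ .
\end{equation}

The Hankel transform diagonalizes $\LL$ on each angular mode, so the spectrum is absolutely continuous. By Weber's integral, $U(t)$ acts on each mode as a dilated Hankel transform between two factors $e^{ir^2/4t}$. Therefore, for bounded $\chi$ and $t\ne0$,
\begin{equation}\label{pc}
\|\chi(r/2|t|)U(t)f\|_2=\|\chi(\sqrt\LL)e^{ir^2/4t}f\|_2 .
\end{equation}

Finally, we use Theorem \ref{thm:main} for $-\Delta$ on $\R^n$ \cite{D1,GV,CKSTT,RV,Vi}; see \cite{TVZ} for \eqref{bound} in the intercritical range. We also use the first part of Theorem \ref{thm:foc} on $\R^n$, where $M_*=\|Q\|_2^2$ \cite{D2}.

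\subsection{The virial identity}
Let $\zeta(t,r)$ be smooth in $r$, linear near $r=0$ and constant for large $r$. Put
\[
\Xi=\zeta_r+\tfrac{n-1}r\zeta,\qquad\mathcal A=\zeta\partial_r+\tfrac12\Xi,\qquad\MM(t)=\operatorname{Im}\int\zeta\,\bar w\,\partial_rw .
\]
If $w$ is locally bounded in time with values in $D(\LL)$ and $(i\partial_t-\LL)w=F(w)+\mathcal R$, then
\begin{equation}\label{virial}
\begin{split}
\MM'={}&2\int\Big(\zeta_r|\partial_rw|^2+\frac\zeta r\big(|\nabla w|^2-|\partial_rw|^2+V|w|^2\big)\Big)-\frac12\int\Delta_g\Xi\,|w|^2\\
&+\frac{\gamma p}{p+2}\int\Xi|w|^{p+2}+\operatorname{Im}\int\zeta_t\,\bar w\,\partial_rw+2\operatorname{Re}\langle\mathcal R,\mathcal Aw\rangle .
\end{split}
\end{equation}
This is the usual computation if $\zeta$ vanishes near the tip. Cutting $\zeta$ off at $r\sim\varepsilon$ changes the first three integrals by $O(\int_{r\lesssim\varepsilon}|\nabla w|^2+r^{-2}|w|^2+|w|^{p+2})$, which tends to zero.

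\subsection{Local theory}
For $p<p^*$ put $\theta=\frac2p-\frac{n-2}2\in(0,1]$ and $(\frac1q,\frac1\rho)=\theta(\frac1{q_*},\frac1{q_*})+(1-\theta)(0,\frac1{2^*})$. Then
\[
\|u\|_{L^qL^\rho}\le\|u\|_Z^\theta\|u\|_{L^\infty L^{2^*}}^{1-\theta}.
\]
For every $p$ we now have $\frac2q+\frac n\rho=\frac2p$. From here on $(a,b)$ is the admissible pair with $\frac2a=1-\frac pq$ and $\frac2b=1-\frac p\rho$. Then $2<a<\infty$ and
\begin{equation}\label{holder}
\|F(u)-F(v)\|_{L^{a'}L^{b'}}\lesssim\big(\|u\|^p_{L^qL^\rho}+\|v\|^p_{L^qL^\rho}\big)\|u-v\|_{L^aL^b}.
\end{equation}
For $p<p^*$ let $W(I)=L^a(I;L^b)$. For $p=p^*$ let $h$ run over $2^{\mathbb Z}$ and put
\[
\|u\|_{W(I)}=\|u\|_{L^{q,2}(I;L^\rho)}+\Big\|h^{-\frac12}\sup_{0<\tau\le h}\|\delta_\tau u\|_{L^a(I\cap(I-\tau);L^b)}\Big\|_{\ell^2}.
\]
In this case we also put $Q_h=e^{-h\LL}-e^{-2h\LL}$, $\tilde q=q/(1+p/2)$ and
\[
d_h(u)=\max_{(q_1,\rho_1)}h^{\frac{n-2}4-\frac1{q_1}-\frac n{2\rho_1}}\|Q_hu\|_{L^{q_1}(I;L^{\rho_1})},\qquad\|u\|_{\BB(I)}=\|d_h(u)\|_{\ell^2},
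\]
where $(q_1,\rho_1)$ runs over $(\infty,2)$, $(\infty,\rho)$, $(\infty,\rho_+)$ and $(\tilde q,\rho)$. This norm controls $L^\infty\dot H^1$. Real interpolation between $L^{\tilde q}L^\rho$ and $L^\infty L^\rho$ gives, for any set $\mathcal S$ of dyadic numbers,
\begin{equation}\label{Jmethod}
\Big\|\sum_{h\in\mathcal S}Q_hu\Big\|_{L^{q,s}L^\rho}\lesssim\|d_h(u)\|_{\ell^s(\mathcal S)},\qquad s\in\{2,q\}.
\end{equation}

\begin{lemma}\label{lem:time}
Let $p=p^*$, let $0$ be an endpoint of $I$, and let $w$ be the Duhamel integral of $F(u)$ from $0$. Then
\[
\|U(t)f\|_{W\cap\BB}\lesssim\|f\|_{\dot H^1},\qquad\|w\|_{W\cap\BB}\lesssim\|u\|_Z^p\|u\|_W .
\]
\end{lemma}

\begin{proof}
Let $m=q/(p+1)$, which is large. Young's inequality and real interpolation in the exponent $m$ give, for $1\le d<m<q_1\le\infty$ and $g\ge0$,
\begin{equation}\label{young}
\Big\|h^{\frac1m-\frac1{q_1}}\big\|[g^d]_h^{1/d}\big\|_{L^{q_1}(\R)}\Big\|_{\ell^2}\lesssim\|g\|_{L^{m,2}(\R)}.
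\end{equation}
Suppose that $(i\partial_t-\LL)v=G$ on $(-T,\infty)$. Put $c_h(v)=h^{-1/2}\sup_{\tau\le h}\|\delta_\tau v\|_S$ and $g(t)=\|G(t)\|_{\rho/(p+1)}$. Since $h\LL[v]_h=i\delta_hv-h[G]_h$,
\[
Q_hv=Q_h(v-[v]_h)+\frac1h\int_h^{2h}e^{-\tau\LL}\big(i\delta_hv-h[G]_h\big)\,d\tau .
\]
By \eqref{heat}, the terms without $G$ contribute $O(c_h(v))$ to $d_h(v)$. The remaining term contributes $O(h^{1/m-1/q_1}\|[g]_h\|_{q_1})$. By \eqref{young} and \eqref{Jmethod},
\[
\|v\|_{W\cap\BB}\lesssim\|c_h(v)\|_{\ell^2}+\|g\|_{L^{m,2}}.
\]
For $v=U(t)f$ we have $c_h\lesssim h^{-1/2}\|\min\{1,h\LL\}f\|_2$, which proves the first estimate.

For the second, reverse time so that $I=(-T,0]$, and extend $w$ and $G=F(u)$ by zero to $t>0$. Then $\|g\|_{L^{m,2}}\lesssim\|u\|_Z^p\|u\|_W$. Apply \eqref{str} to $\delta_\tau w$. On $t<-\tau$ its forcing term $\delta_\tau F(u)$ is controlled by \eqref{holder}. On $(-\tau,0)$ the forcing term is $-G$. We measure it in the dual admissible space $L^dL^{\rho/(p+1)}$, where $\frac1d=\frac1m+\frac12$, and use \eqref{young} with $q_1=\infty$. This gives $\|c_h(w)\|_{\ell^2}\lesssim\|u\|_Z^p\|u\|_W$.
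\end{proof}

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item[(i)] Each $u_0\in\HH$ has a maximal solution, and $\EE$ is conserved. Uniqueness holds in $L^\infty\HH\cap Z$.
\item[(ii)] If $0$ is an endpoint of $I$ and $\|U(t)u_0\|_{W(I)}$ is small in terms of $\EE(u_0)$, then $u$ exists on $I$ and $\|u\|_{Z(I)}$ is small. For small data, $\|u\|^2_{Z(\R)}\lesssim\EE(u_0)$.
\item[(iii)] If $\|u\|_{Z(I)}\le A$, then $I$ splits into $C(A,\EE(u))$ intervals on which $u$ is bounded by $C(\EE(u))$ in $W\cap S$ (if $p<p^*$) or in $W\cap\BB$ (if $p=p^*$). The solution extends past finite endpoints of $I$ and scatters in $\HH$ at infinite ones.
\item[(iv)] If $p=4/n$, with mass below $M_*$ when $\gamma=-1$, then $\|u(t)\|_{\dot H^1}\lesssim\|u(t')\|_{\dot H^1}$ for all $t,t'$.
\item[(v)] If $p>4/n$, then for every $R>0$ and every compact $I$,
\begin{equation}\label{vir2}
\int_I\Big(\|u\|^2_{\dot H^1}-C\int_{r\ge R}\big(|\nabla u|^2+r^{-2}|u|^2+|u|^{p+2}\big)\Big)dt\lesssim R^2E(u).
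\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The difference of two solutions with the same datum lies in $S$ on bounded intervals, so \eqref{str} and \eqref{holder} give uniqueness. For $p=4/n$ they give (i)--(iii), and continuous dependence in $S$, by the usual contraction.

For $p=p^*$ and bounded $I$, Lemma \ref{lem:time} shows that the Duhamel map preserves
\[
\{u\in U(t)u_0+S(I):\ \|u\|_{W}\le2\|U(t)u_0\|_{W}\}
\]
when the last norm is small. This set is complete for the distance of $S(I)$, and the map is a contraction by \eqref{holder}. As $\|U(t)u_0\|_{W(I)}\to0$ with $|I|$, we get existence and (ii). On an interval with small $Z$ norm, the lemma bounds $u$ in $W\cap\BB$ and gives
\[
\|u(t)-U(t-t')u(t')\|_{\dot H^1}\lesssim\|u\|^p_{Z([t',t])}\|u(t')\|_{\dot H^1}.
\]
This yields continuity in $\dot H^1$ and, once the energy is conserved, (iii).

Next put $F_j(u)=\gamma\min\{|u|,j\}^pu$. Take $f_j\in C_c^\infty(X)$ converging to $u_0$ in $\HH$, or in $H^1$ for (iv). Let $u_j$ solve \eqref{nls} with $F_j$ and $f_j$. Since $F_j$ is Lipschitz, $u_j$ is global. Gronwall's inequality for $\delta_hu_j$ shows that $u_j$ is locally Lipschitz into $L^2$, hence locally bounded in $D(\LL)$. So $u_j$ conserves its mass and its own energy, and satisfies the analogue of \eqref{virial}.

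Estimate \eqref{holder} and Lemma \ref{lem:time} hold uniformly for $F_j$. Thus $u_j-U(t)f_j\to u-U(t)u_0$ in $S$, locally in time. In the intercritical range $u_j$ is bounded in $L^\infty H^1$, and this limit constructs a global solution. For $p=4/n$ we obtain (iv) from \eqref{GN}. For $p>4/n$, Fatou's lemma gives $E(u(t))\le E(u_0)$, and time reversal gives equality. Hence $u$ is continuous in $\dot H^1$ and $u_j(t)\to u(t)$ in $\dot H^1$. Taking $\zeta=r$ for $r\le R$ and $\zeta=0$ for $r\ge2R$ in \eqref{virial} and letting $j\to\infty$ proves (v).

In the intercritical range, (ii) and the bounds in (iii) follow from \eqref{holder}, interpolation and a continuity argument. They give scattering in $L^2$ to some $u_+\in H^1$. By (ii) and \eqref{holder}, the solutions equal to $U(T)u_+$ at time $T$ converge to $u$ in $L^2$ at a fixed large time as $T\to\infty$. Since $\|U(T)u_+\|_{p+2}\to0$, we get $E(u)\le\frac12\|u_+\|^2_{\dot H^1}$. So $U(-t)u(t)\to u_+$ strongly in $H^1$.
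\end{proof}

\section{Wave packets on the cone}\label{sec:frames}

To avoid repeated extraction of subsequences we fix a free ultrafilter on $\mathbb N$. All limits in $k$, and the symbols $o(1)$ and $O(1)$, refer to it. Let $\hh$ be the Hilbert space of bounded sequences $f=(f_k)$ in $L^2(X)$, modulo null sequences, with inner product $\lim\langle f_k,f_k'\rangle$.

\subsection{Frames}
A \emph{frame} $\FF$ consists of base times $t_k$, scales $\lambda_k>0$, and the data below. We describe these after \emph{normalizing}, that is, after translating and dilating so that $t_k=0$ and $\lambda_k=1$. Functions are rescaled so as to preserve $L^2$, except for energy-critical solutions, where we preserve $\dot H^1$.

A \emph{tip frame} has no further data. Its model space is $X_\FF=X$ and its \emph{window} is $J=\R$. We put $\Gamma_k(t)=\mathrm{Id}$, $\LL_\FF=\LL$, $v_k=0$ and $r_k(t)=0$.

A \emph{ray frame} has points $z_k\in X$ and vectors $\xi_k\in T_{z_k}X$ with
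\[
r_k:=r(z_k)\to\infty,\qquad v_k:=|\xi_k|=O(r_k).
\]
Since $\operatorname{Hess}r^2=2g$, the geodesic $\exp_{z_k}(2t\xi_k)$ is at distance $r_k(t)=|r_k\partial_r+2t\xi_k|$ from the tip. Its angular momentum $m_k=r_k|\xi_k^\perp|$ is conserved, where $\xi_k^\perp$ is the part of $\xi_k$ orthogonal to $\partial_r$. For some $\alpha\in\R$,
\[
r_\infty(t)^2:=\lim\frac{r_k(t)^2}{r_k^2}=(1+2\alpha t)^2+4\kappa^2t^2,\qquad\kappa=\lim\frac{m_k}{r_k^2}.
\]
The window $J$ is the component of $\{r_\infty>0\}$ containing $0$. The frame is \emph{curved} if $\kappa>0$, and then $J=\R$. It is \emph{flat} if $\kappa=0$. Then $J$ is $\R$, or a half-line whose endpoint $t_*$ we call the collision time.

For a ray frame put $X_\FF=\R^n$. Take Fermi coordinates $(x_1,x')$ along the geodesic (along any geodesic through $z_k$ if $\xi_k=0$). For $t\in J$ and $\psi\in C_c^\infty(\R^n)$ define
\[
(\Gamma_k(t)\psi)(x_1,x')=e^{i(v_kx_1-v_k^2t)}\psi(x_1-2v_kt,x').
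\]
These maps are asymptotically isometric in $L^2$. On compact parts of $J$ we have $g^{11}=1+\mathrm{Rm}_k(x',x')+O(r_k^{-3})$, where $\mathrm{Rm}_k$ is the Jacobi curvature operator. The other coefficients of $\LL$ differ from the Euclidean ones by $O(r_k^{-2})$. Hence, for $\Psi\in C_c^\infty(J\times\R^n)$,
\begin{equation}\label{model}
(i\partial_t-\LL)\Gamma_k\Psi=\Gamma_k(i\partial_t-\LL_\FF)\Psi+o(1),\qquad\LL_\FF=-\Delta+\Omega(t)x'\cdot x',
\end{equation}
uniformly, where $\Omega=\lim v_k^2\mathrm{Rm}_k$ is smooth on $J$. The curvature tensor of a cone is $O(r^{-2})$ and annihilates $\partial_r$. So $|\Omega|\lesssim\kappa^2r_\infty^{-4}$, and $\LL_\FF=-\Delta$ in flat frames.

Let $U_\FF(t,s)$ be the unitary propagator of $\LL_\FF$. In a ray frame it preserves Schwartz functions, and \eqref{model} gives
\begin{equation}\label{prop}
U(t-s)\Gamma_k(s)\psi=\Gamma_k(t)U_\FF(t,s)\psi+o(1)\quad\text{in }L^2,
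\end{equation}
locally uniformly for $t,s\in J$. Here $\Gamma_k$ is extended to $L^2$ by density, modulo $o(1)$. In the original variables, the \emph{packets} $U(-t_k)\Gamma_k(0)\psi$ form a closed subspace $\hh_\FF\subset\hh$, isometric to $L^2(X_\FF)$.

In the definition of $\hh_\FF$ we may replace the Fermi coordinates by any coordinates at $z_k$ that are uniformly smooth at scale $r_k$, keeping a linear phase with gradient $\xi_k$. Indeed, as $v_k=O(r_k)$, the phase changes by a convergent quadratic form plus $o(1)$.

Two frames are \emph{equivalent} if their scales are comparable, their windows contain a common time, and either both are tip frames, or both are ray frames whose positions and velocities at that time differ by $O(1)$. By the Jacobi equation, the last property then holds throughout the window. The coordinate changes and the ratios of the phase factors converge. So equivalent frames have the same window, the same space $\hh_\FF$ and, up to $o(1)$, the same sequences $\Gamma_k\Psi$ with $\Psi\in C_c(J\times X_\FF)$.

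Two ray frames are \emph{adjacent} if their scales are comparable and their windows are the two components of $\R\setminus\{t_*\}$.

\subsection{Refocusing}
The \emph{distribution} of a self-adjoint operator in a state means its spectral measure.

\begin{lemma}\label{lem:dist}
Let $\FF$ be normalized and $\psi\in L^2(X_\FF)$. Each of the following converges weakly to a measure of mass $\|\psi\|_2^2$ without atoms:
\begin{enumerate}
\item[(a)] the distribution of $\sqrt\LL-v_k$ in $\Gamma_k(0)\psi$;
\item[(b)] the distribution of $(r-r_k(\tau_k))/2|\tau_k|$ in $U(\tau_k)\Gamma_k(0)\psi$, if $|\tau_k|\gtrsim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For tip frames use \eqref{pc} and the absence of eigenvalues. Consider a ray frame and $\psi\in C_c^\infty$. If $v_k\to v<\infty$, then
\[
\LL\Gamma_k(0)\psi=\Gamma_k(0)|D+ve_1|^2\psi+o(1).
\]
If $v_k\to\infty$, then
\[
(2v_k)^{-1}(\LL-v_k^2)\Gamma_k(0)\psi=\Gamma_k(0)D_1\psi+o(1).
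\]
Since $C_c^\infty$ is a core for both limit operators, the same relations hold for resolvents, and hence for bounded continuous functions of the operators. This proves (a).

In normal coordinates at $z_k$ we have $r^2=|r_k\partial_r+x|^2$. So $e^{ir^2/4\tau_k}\Gamma_k(0)\psi$ is a packet of the ray frame with vectors $\xi_k+r_k\partial_r/2\tau_k$. These have length $r_k(\tau_k)/2|\tau_k|$. Now (b) follows from (a) and \eqref{pc}.
\end{proof}

\begin{proposition}\label{prop:overlap}
If $\hh_\FF$ and $\hh_{\FF'}$ are not orthogonal, then $\FF$ and $\FF'$ are equivalent or adjacent.
\end{proposition}

\begin{proof}
Take $f\in\hh_\FF$ and $f'\in\hh_{\FF'}$ with $\langle f,f'\rangle\ne0$, and normalize $\FF$. Suppose that $\lambda_k'\to\infty$. By (a), the distribution of $\sqrt\LL$ in $f_k'$ concentrates on intervals of length $o(1)$, and $f_k$ has mass $o(1)$ on them. This is impossible. By symmetry the scales are comparable, and we may take $\lambda_k'=1$.

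Up to arbitrarily small mass, $U(t_k')f_k'$ lives in a shell $|r-r_k'(t_k')|\le C$. If $|t_k'|\to\infty$, then by (b) the function $U(t_k')f_k$ has mass $o(1)$ there. So $t'=\lim t_k'$ is finite.

Now apply (b) to both frames at any large fixed time $t$. It gives $r_k(t)-r_k'(t)=O(1)$. So either both are tip frames, and they are equivalent, or both are ray frames and $r_\infty$, $r_\infty'$ are proportional. In the second case they are adjacent if $t'\notin J$. If $t'\in J$, then \eqref{prop} expresses $U(t_k')f_k$ through $\Gamma_k(t_k')$. Two such packets at the same time are asymptotically orthogonal unless their positions and velocities differ by $O(1)$. So the frames are equivalent.
\end{proof}

\subsection{Tight sequences}
Let $u_k$ be bounded in $Z(\R)$. Its \emph{profile} $u^\FF$ is the weak limit on $J\times X_\FF$ of the normalized pull-backs $\Gamma_k^{-1}u_k$. We call $u_k$ \emph{tight} if for every $\varepsilon>0$ there are finitely many frames $\FF^j$ and functions $\Psi^j\in C_c(J^j\times X_{\FF^j})$ with
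\begin{equation}\label{tight}
\lim\Big\|u_k-\sum_j\Gamma_k^j\Psi^j\Big\|_Z<\varepsilon .
\end{equation}
Tight sequences form a closed linear space, which is preserved by restriction to time intervals $I_k$. Sums over $\FF$ below run over equivalence classes.

\begin{lemma}\label{lem:tight}
If $u_k$ is tight, then $\Gamma_k^{-1}u_k\to u^\FF$ locally in measure for every frame, and $\lim\|u_k\|_Z^2\le\sum_\FF\|u^\FF\|_Z^2$.
\end{lemma}

\begin{proof}
We claim that $\Gamma_k^{-1}\Gamma_k'\Psi'\to0$ locally in measure unless $\FF'$ is equivalent to $\FF$. If the scales are not comparable, then the support or the height of this function tends to zero. Suppose that they are comparable and that the support meets a compact set in measure $\gtrsim1$. Then the frames are of the same kind and their windows meet. For ray frames, the geodesics are within $O(1)$ at two times a small fixed distance apart. Their speeds are $O(r_k)$ and the injectivity radius is $\gtrsim r_k$, so their velocities differ by $O(1)$. This proves the claim.

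We may take the frames in \eqref{tight} inequivalent. The claim, with $\varepsilon\to0$, gives the convergence in measure. So we can remove from the support of each $\Gamma_k^j\Psi^j$ a set of normalized measure $o(1)$, leaving a set $E_k^j$ on which the convergence is uniform. Outside $\bigcup_jE_k^j$ the sum in \eqref{tight} tends to zero in $Z$, so $u_k$ has norm at most $\varepsilon+o(1)$ there. Both exponents of $Z$ are at least $2$. Hence the square of the norm on $\bigcup_jE_k^j$ is at most $\sum_j\|u^{\FF^j}\|_Z^2+o(1)$.
\end{proof}

\section{The inverse Strichartz theorem}\label{sec:inv}

In this section we show that packets account for the whole Strichartz norm.

\begin{theorem}\label{thm:inv}
Let $f\in\hh$ and let $I_k$ be intervals with $\lim\|U(t)f_k\|_{L^{q_*}(I_k\times X)}>0$. Then there is a frame $\FF$ with base times $t_k\in I_k$ such that $f$ is not orthogonal to $\hh_\FF$.
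\end{theorem}

\subsection{A local statement}
Let $\varphi(t,x,\xi)$ be a phase on a fixed bounded set, with $0\le t\le1$ and $\varphi(0,x,\xi)=x\cdot\xi$. We assume that it is within $\delta$ of $x\cdot\xi-t|\xi|^2$ in $C^m$, where $\delta$ and $m$ depend only on $n$. Phases and amplitudes range over bounded subsets of $C^\infty$.

We use the following case of Lee's theorem \cite[Theorem 1.1]{Lee}; see also \cite{BS}. Let $T_jg=\int e^{iR\varphi}a_jg(\xi)\,d\xi$, where $R\ge1$ and the $\xi$-supports of $a_1$ and $a_2$ are at distance $\gtrsim1$. Then, uniformly in $\varphi$ and $a_j$,
\begin{equation}\label{lee}
\|T_1g_1\,T_2g_2\|_{L^{q_0}(\R^{1+n})}\lesssim R^{-\frac{n+1}{q_0}+\frac1{2(n+3)}}\|g_1\|_2\|g_2\|_2,\qquad q_0=\frac{n+3}{n+1}.
\end{equation}
For small $h$ put
\[
T_hf(t,x)=(2\pi h)^{-n}\int e^{i\varphi(t,x,\xi)/h}a(t,x,\xi)\hat f(\xi/h)\,d\xi .
\]

\begin{lemma}\label{lem:local}
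Suppose that $\|f\|_2\le1$ and that $|T_hf|\ge c_0h^{-n/4}$ on a set of measure $c_0h^{n/2}$. Then there are a ball $B$ and a cube $\tau$, both of size at most $C\sqrt h$, with $\|\one_B\one_\tau(hD)f\|_2\ge c$. The constants $C,c>0$ depend only on $c_0$.
\end{lemma}

\begin{proof}
For a dyadic cube $\tau$ of side $\theta\ge\sqrt h$ and centre $\xi_\tau$, put $f_\tau=\one_\tau(hD)f$ and $y_\tau(t,x)=\partial_\xi\varphi(t,x,\xi_\tau)$. When $T_h$ acts on $f_\tau$, we insert in the amplitude a smooth cutoff to a slightly larger cube. Integration by parts shows that the kernel at $(t,x;y)$ is $O(h^{-n}\theta^n)$, and that it decays rapidly in $\theta|y_\tau-y|/h$ when $|y_\tau-y|\ge C\theta$.

Let $\tau$ and $\tau'$ have side $\theta$ and distance comparable to $\theta$. Use $(t,y_\tau)$ as coordinates. Write $\xi=\xi_\tau+\theta\eta$ and $y_\tau=y_0+\theta w$, with $y_0\in\theta\mathbb Z^n$ and $|w|\lesssim1$. Up to terms that depend only on $(t,w)$ or only on $\eta$, Taylor's formula gives
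\[
\varphi/h=R\big(w\cdot\eta-t|\eta|^2+O_{C^{m-2}}(\delta)\big),\qquad R=\theta^2/h .
\]
Apply \eqref{lee} to the parts of $f_\tau$ and $f_{\tau'}$ within $C\theta$ of $y_0$, and the kernel bound to the other parts. Summing over $y_0$ by the Cauchy--Schwarz inequality, we get
\begin{align*}
\|T_hf_\tau\,T_hf_{\tau'}\|_{q_0}&\lesssim h^{-n}\theta^{n+\frac n{q_0}}R^{-\frac{n+1}{q_0}+\frac1{2(n+3)}}\|f_\tau\|_2\|f_{\tau'}\|_2\\
&=h^{-\frac n2+\frac n{2q_0}}R^{-\frac1{2(n+3)}}\|f_\tau\|_2\|f_{\tau'}\|_2 .
\end{align*}
Make a Whitney decomposition of $(T_hf)^2$ and stop at $\theta=K\sqrt h$. The separated pairs contribute $O(K^{-1/(n+3)}h^{-n/2+n/2q_0})$ in $L^{q_0}$. The rest is $O(\Sigma)$, where $\Sigma=\sum|T_hf_\tau|^2$ over the cubes of side $K\sqrt h$. Fix $K$ large in terms of $c_0$. By Chebyshev's inequality, $\Sigma\gtrsim h^{-n/2}$ on a set of measure $\gtrsim h^{n/2}$. Thus $\|\Sigma\|_2^2\gtrsim h^{-n/2}$.

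Let $\mu=\sum_\tau|f_\tau(y)|^2dy\otimes\delta_{\xi_\tau}$, a measure of mass at most one. By the kernel bound,
\[
\Sigma(t,x)\lesssim h^{-n/2}\int\big(1+|y_\tau(t,x)-y|/\sqrt h\big)^{-2n-2}d\mu(y,\xi_\tau).
\]
Along a curve on which $y_\tau$ is constant, $y_{\tau'}-y_\tau$ vanishes at $t=0$ and has derivative $2(\xi_\tau-\xi_{\tau'})+O(\delta|\xi_\tau-\xi_{\tau'}|)$. Integrating first along these curves gives
\[
\|\Sigma\|_2^2\lesssim h^{-n/2}\iint\Big(1+\frac{|y-y'|+|\xi-\xi'|}{\sqrt h}\Big)^{-1}d\mu(y,\xi)\,d\mu(y',\xi').
\]
So the double integral is $\gtrsim1$, and some ball of radius $C\sqrt h$ has $\mu$-measure $\gtrsim1$. This ball involves boundedly many cubes $\tau$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:inv}}
We omit $k$ and write $u=U(t)f$. Constants may depend on $f$ and on the limit in the hypothesis.

\textbf{Step 1: a time scale.} Split $I$ into $m$ intervals on which $\|u/r\|_{L^2L^2}\lesssim m^{-1/2}$. Use Duhamel's formula, \eqref{smooth} for $V=0$ and the Christ--Kiselev lemma. On each interval they give $u=U^0(t)f'+O(m^{-1/2})$ in $L^{q_*}$, with $\|f'\|_2=\|f\|_2$. On one of the intervals, $I'$, the norm of $u$ is $\gtrsim m^{-1/q_*}$. We fix $m$ so large that this dominates the error.

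Then $|\langle U^0f',G\rangle|\gtrsim1$ for $G=\one_{I'}|u|^{q_*-2}u$. Put $g(t)=\|G(t)\|_{q_*'}$, which is bounded in $L^{q_*'}(\R)$. By \eqref{TT}, $\int g\,(|t|^{-2/q_*}*g)\gtrsim1$. Splitting the convolution at the optimal distance gives
\[
|t|^{-2/q_*}*g\lesssim\Big(\sup_{I''}|I''|^{-1/q_*}\int_{I''}g\Big)^{\frac{q_*-2}{q_*-1}}(Mg)^{\frac1{q_*-1}},
\]
where $M$ is the maximal function. So $\int_{I''}g\gtrsim|I''|^{1/q_*}$ for some interval $I''\subset I'$.

Normalize $I''=[0,1]$. Then $\|u\|_{L^{q_*-1}([0,1];L^{q_*})}\gtrsim1$. The set where $|u|$ is small contributes little to this norm, by the mass bound. A set of small measure contributes little, by H\"older's inequality and \eqref{str}. Hence, for some $c>0$,
\begin{equation}\label{level}
|\{(t,z)\in[0,1]\times X:\ |u|\ge c\}|\ge c .
\end{equation}
A bound of this form survives errors that are small in $L^2([0,1]\times X)$.

\textbf{Step 2: a chart.} Cover $X$ by $B_0=\{r<2\}$ and by balls $B_\alpha$ of radius $\delta_0r_\alpha$ on which $r\sim r_\alpha$. Here $r_\alpha\ge1$ is dyadic, $r_0=1$, and each value of $r_\alpha$ occurs boundedly often. The small constant $\delta_0$ depends on $Y$. Let $\chi_\alpha$ be an adapted partition of unity and put
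\[
u_\alpha=\chi_\alpha\Pi_\alpha u,\qquad\Pi_\alpha=e^{-\varepsilon^2\LL/r_\alpha^2}.
\]
In $L^2([0,1]\times X)$, estimate \eqref{smooth} and the spectral theorem give
\begin{align*}
\sum_\alpha\|\chi_\alpha u-u_\alpha\|^2&\lesssim\sum_\alpha r_\alpha\|\LL^{-1/4}(1-\Pi_\alpha)f\|_2^2\lesssim\varepsilon,\\
\sum_\alpha\|(i\partial_t-\LL)u_\alpha\|^2&\lesssim\sum_\alpha\big(r_\alpha^{-2}\|\LL^{1/2}\Pi_\alpha f\|_2^2+r_\alpha^{-4}\big)\lesssim\varepsilon^{-2}.
\end{align*}
Fix $\varepsilon$ so that $\sum u_\alpha$ satisfies \eqref{level}. By \eqref{str}, $\sum\|u_\alpha\|_{L^{q_*}}^2\lesssim1$. Since $q_*>2$, all but boundedly many terms are together negligible in $L^{q_*}$. So a single $u_\alpha$ satisfies \eqref{level}, with a smaller $c$.

If $r_\alpha$ stays bounded, then $\chi_\alpha\Pi_\alpha$ is a fixed compact operator, and $\|u_\alpha(t_k)\|_2\gtrsim1$ for some $t_k\in[0,1]$. So $u(t_k)$ has a nonzero weak limit, and a tip frame has the required property.

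\textbf{Step 3: the case $r_\alpha\to\infty$.} Put $\ell=\delta_0r_\alpha$ and $h=(B\ell^2)^{-1}$, with $B$ a large constant. Take normal coordinates on $B_\alpha$, divide lengths by $\ell$, multiply times by $B$, and preserve the norm of $L^2(X)$. The metric is now $O(\delta_0^2)$-close to the Euclidean one on a large ball.

Let $\beta$ be a smooth cutoff to $|\xi|\le1$ and put $w=\beta(hD)u_\alpha$. Since $\|h\nabla u_\alpha\|_2\lesssim1/B$, we can fix $B$ so that $|w|\gtrsim h^{-n/4}$ on a set of measure $\gtrsim h^{n/2}$. Moreover,
\[
(ih\partial_t+h^2\Delta_g)w=O(h)\quad\text{in }L^2([0,B]\times\R^n).
\]
Split $[0,B]$ into $m\ge B$ equal intervals $[s_j,s_{j+1}]$. Let $T_h$ be the WKB parametrix \cite{BGT}, with $\partial_t\varphi+|\nabla\varphi|_g^2=0$. Its phase is of the above type if $\delta_0$ is small. By the energy inequality, $w(t)$ equals $(T_hw(s_j))(t-s_j)$ on the $j$th interval, with a total error $O(m^{-1}+h)$ in $L^2_{t,x}$. For large fixed $m$, Lemma \ref{lem:local} therefore applies to some $w(s_j)$.

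Let $z_k$ and $\xi_k$ correspond to the centres of the ball and the cube given by the lemma. In the variables of Step 2 both sets have bounded size, and $|\xi_k|\lesssim(h\ell)^{-1}=O(r_\alpha)$. So we have a ray frame, based at the time corresponding to $s_j$. The product of bounded cutoffs in position and frequency is compact. Hence $w(s_j)$ has a nonzero weak limit in this frame. Each of $\beta(hD)$, $\chi_\alpha$ and $\Pi_\alpha$ acts on $\Gamma_k(0)\psi$ as a scalar, up to $o(1)$; for $\Pi_\alpha$ this follows from Lemma \ref{lem:dist}(a). So $u$ also has a nonzero weak limit at that time.\qed

\subsection{Extinction and tightness}

\begin{corollary}\label{cor:ext}
Let $\FF$ be normalized and $f\in\hh_\FF$. Let $I^j$ be $(j,\infty)$, $(-\infty,-j)$ or, if there is a collision time, $(t_*-\frac1j,t_*+\frac1j)$. Then
\[
\lim_{j\to\infty}\lim_k\|U(t)f_k\|_{L^{q_*}(I^j\times X)}=0 .
\]
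The same holds in every admissible norm whose time exponent lies in $(2,\infty)$.
\end{corollary}

\begin{proof}
Otherwise the norm on $I^{j(k)}$ is bounded below for some $j(k)\to\infty$. Theorem \ref{thm:inv} then gives a frame that is not orthogonal to $\FF$ and whose base times tend to $\pm\infty$ or to $t_*$. This contradicts Proposition \ref{prop:overlap}. The last assertion follows by interpolation with \eqref{str}.
\end{proof}

\begin{proposition}\label{prop:tight}
Let $u_k$ be solutions of \eqref{nls} on intervals $I_k$, with $\EE(u_k)$ and $\|u_k\|_{Z(I_k)}$ bounded. Then $\one_{I_k}u_k$ is tight.
\end{proposition}

\begin{proof}
\textbf{Step 1: linear solutions are tight in $L^{q_*}$.} The $f\in\hh$ for which $U(t)f_k$ is tight form a closed subspace. By Theorem \ref{thm:inv} it contains every $f$ orthogonal to all the $\hh_\FF$. So let $f\in\hh_\FF$. By Corollary \ref{cor:ext} it suffices to consider a compact interval $I$ that avoids $t_*$. If $I\subset J$, use \eqref{prop} and interpolation with \eqref{str}.

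Otherwise write $f=f'+f''$, where $f'$ is the projection onto the closed span of the $\hh_{\FF'}$ with $\FF'$ adjacent to $\FF$. The windows of these frames contain $I$, so $U(t)f'$ is tight on $I$. Suppose that $U(t)f''$ does not tend to zero on $I$. Then $f''$ is not orthogonal to some frame $\mathcal G$ based in $I$. So $\mathcal G$ is not orthogonal to $\FF$ or to some $\FF'$. In both cases Proposition \ref{prop:overlap} and the position of its base time show that $\mathcal G$ is adjacent to $\FF$. This contradicts the definition of $f''$.

\textbf{Step 2: $p<p^*$.} The sequence $F(u_k)$ is bounded in $L^{a'}L^{b'}$. Split $I_k$ into $m$ intervals on which its norm is $O(m^{-1/a'})$. On each of them replace $u_k$ by the linear solution with the same initial value. The total error in $Z$ is $O(m^{1/q_*-1/a'})$, which is small for large $m$. Now apply Step 1.

\textbf{Step 3: $p=p^*$.} By Proposition \ref{prop:local}(iii) we may assume that $u_k$ is bounded in $\BB(I_k)$. By \eqref{Jmethod}, the terms $Q_hu_k$ with $d_h\le\varepsilon$ contribute $O(\varepsilon^{1-2/q})$ in $Z$. There are $O(\varepsilon^{-2})$ other terms. So it suffices to treat one term $v_k$, rescaled so that $h=1$. It is bounded in $L^\infty H^1\cap L^\infty L^{\rho_+}\cap L^{\tilde q}L^\rho$, and by the equation it is uniformly Lipschitz into $L^2$.

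Cover $\R\times X$ with bounded overlap by cylinders $[j,j+1]\times B$, where $B$ is a unit ball. Call a cylinder heavy if $\|v_k(t)\|_{L^2(B)}\ge\varepsilon$ at one of its times. The Lipschitz bound and the bounds in $L^{\tilde q}L^\rho$ and $L^\infty L^2$ show that there are at most $C(\varepsilon)$ heavy cylinders. On each of them $v_k$ is precompact in $Z$, by the Rellich and Arzel\`a--Ascoli theorems. So it converges there in a tip frame or in a ray frame with $\xi_k=0$. Off the heavy cylinders, the Gagliardo--Nirenberg inequality on each ball gives $\|v_k(t)\|_{q_*}^{q_*}\lesssim\varepsilon^{4/n}$. Interpolation makes this part $O(\varepsilon^c)$ in $Z$.
\end{proof}

\section{The minimal counterexample}\label{sec:min}

Let $\Lambda(e)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions on compact intervals with $\EE(u)\le e$. Put $E_c=\sup\{e:\Lambda(e)<\infty\}$. By Proposition \ref{prop:local}(ii), $E_c>0$ and
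\begin{equation}\label{lin}
\Lambda(e)^2\le C(e')\,e\qquad\text{for }e\le e'<E_c .
\end{equation}
By Proposition \ref{prop:local}(iii), we must show that $E_c=\infty$ if $\gamma=1$ and that $E_c\ge M_*$ if $\gamma=-1$. \emph{From now on we assume the contrary.}

\subsection{The profiles of nonlinear solutions}
Let $u_k$ be solutions on $I_k=[0,T_k]$, extended by zero, with
\[
\EE(u_k)\to E_c,\qquad\|u_k\|_{Z(I_k)}=A .
\]
For a frame $\FF$, let $I_\FF$ be the intersection of its window with the limit of the normalized intervals $I_k$. The profile $u^\FF$ is supported in $I_\FF$.

We call $\FF$ \emph{active} if $p=4/n$, or if $v_k=O(1)$ and either $p=p^*$ or $\lambda_k\sim1$. For $p>4/n$ we represent active ray frames with $\xi_k=0$. In the intercritical range we represent active frames with $\lambda_k=1$, and we call $\FF$ \emph{linear} if $\lambda_k\to\infty$. In all other frames the $\dot H^1$ bound forces $u^\FF=0$, and we discard them. An active frame is \emph{essential} if it is a tip frame or is curved. Curved essential frames occur only for $p=4/n$.

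Let $\mathfrak F$ be the set of classes of frames whose window is unbounded below. No two of them are adjacent, so \emph{the spaces $\hh_\FF$, $\FF\in\mathfrak F$, are mutually orthogonal}. For $\FF\in\mathfrak F$ let $\phi_\FF$ be the weak limit of $\Gamma_k(0)^{-1}U(t_k)u_k(0)$. We define $e_\FF$ as follows.
\begin{itemize}
\item If $p=4/n$ or $\FF$ is linear, $e_\FF=\|\phi_\FF\|_2^2$.
\item Otherwise, if $t_k/\lambda_k^2$ is bounded, we take $t_k=0$ and $e_\FF=\EE(\phi_\FF)$.
\item In the remaining case, $e_\FF$ is the quadratic part of $\EE(\phi_\FF)$.
\end{itemize}
Here $\EE$ is computed with $\LL_\FF$. Note that $e_\FF$ depends only on the data $u_k(0)$.

\begin{proposition}\label{prop:struct}
We have $\sum_{\mathfrak F}e_\FF\le E_c$ and
\begin{equation}\label{struct}
A^2\le C(E_c)+\sum_{\FF\text{ essential}}\|u^\FF\|_Z^2 .
\end{equation}
If $\FF$ is essential and $u^\FF\ne0$, then $u^\FF$ solves $i\partial_tu=\LL_\FF u+F(u)$ on $I_\FF$, with $\EE(u^\FF)=e_\FF$ and $\|u^\FF\|_Z\le\Lambda(e_\FF)$. If in addition $e_\FF=E_c$, then all other profiles vanish and $\|u^\FF\|_Z=A$.
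\end{proposition}

\begin{proof}
\textbf{Step 1: the sum of the $e_\FF$.} The masses are controlled by Bessel's inequality for $u_k(0)$. Let $p>4/n$. In an active frame, bounded continuous functions of $\LL$ act on packets as the same functions of $\LL_\FF$, by the proof of Lemma \ref{lem:dist}. Testing against $\LL^{1/2}\Gamma_k(0)\psi$ shows that the projection of $\LL^{1/2}u_k(0)$ onto $\hh_\FF$ is given by $\LL_\FF^{1/2}\phi_\FF$. So Bessel's inequality also controls the kinetic energies. Inequivalent active frames based at time zero are separated in position or in scale. Hence Fatou's lemma controls the potential energies.

\textbf{Step 2: the limit equation.} Suppose that $I_\FF$ has interior points. By Proposition \ref{prop:tight} and Lemma \ref{lem:tight}, the pull-backs of $u_k$ converge locally in measure. Those of $F(u_k)$ are bounded in $L^{a'}L^{b'}$ if $p<p^*$, and in $L^{q/(p+1)}L^{\rho/(p+1)}$ if $p=p^*$. In an active frame they therefore converge weakly to $F(u^\FF)$. In a linear frame they carry the factor $\lambda_k^{2-np/2}\to0$ and converge weakly to zero.

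By \eqref{model} and \eqref{prop}, $u^\FF$ solves the nonlinear or the linear equation for $\LL_\FF$, respectively. The pull-backs of $u_k(t)$ are weakly equicontinuous in $t$, so they converge weakly to $u^\FF(t)$ at each time. The homogeneous Strichartz estimates pass to weak limits and hold for $U_\FF$. With the Christ--Kiselev lemma, this makes the $L^2$ local theory available in curved frames as well.

\textbf{Step 3: $\EE(u^\FF)=e_\FF$ for $\FF\in\mathfrak F$.} In linear frames $\EE$ stands for the mass. The claim follows from Step 2 if $I_\FF$ has a finite left endpoint. Otherwise $u^\FF$ scatters at $-\infty$, since its $Z$ norm is finite. We must show that its scattering state is $\phi_\FF$. Normalize $\FF$ and let $f_k=\Gamma_k(0)\psi$.

For $p<p^*$, pair Duhamel's formula between the initial time and the time $-j$ with $U(t)f_k$. This gives
\[
|\langle U_\FF(0,-j)u^\FF(-j)-\phi_\FF,\psi\rangle|\lesssim\lim_k\|U(t)f_k\|_{L^a((-\infty,-j);L^b)},
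\]
which tends to zero by Corollary \ref{cor:ext}.

For $p=p^*$, pair with $U(t+1)f_k-U(t)f_k$ instead. On each interval of Proposition \ref{prop:local}(iii), a change of variables moves the difference onto $F(u_k)$, apart from two integrals over intervals of length at most one. Now $\delta_1F(u_k)$ is bounded in $L^{a'}L^{b'}$. On unit intervals $F(u_k)$ is bounded in the dual admissible space $L^dL^{\rho/(p+1)}$ of Lemma \ref{lem:time}. So Corollary \ref{cor:ext} applies again. Thus $\LL_\FF^{1/2}$ applied to the difference of the two states is orthogonal to $m(\LL_\FF)\psi$, where $m(x)=(e^{-ix}-1)/\sqrt x$. These vectors are dense, so the states agree.

\textbf{Step 4: conclusion.} Steps 1 and 3 show that $\sum\EE(u^\FF)\le E_c$ over the frames whose window is unbounded below. Reversing time and starting from $T_k$, we get the same bound over the frames whose window is unbounded above. Every frame belongs to one of these two families.

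An active frame that is not essential is flat. There the Euclidean theorems and the small data theory give $\|u^\FF\|_Z^2\le C(E_c)\EE(u^\FF)$; for $\gamma=-1$ we use $E_c<M_*\le\|Q\|_2^2$. In linear frames this bound is the Strichartz estimate. Lemma \ref{lem:tight} now gives \eqref{struct}.

In a tip frame $\|u^\FF\|_Z\le\Lambda(e_\FF)$ by definition. In a curved frame with $\Lambda(e_\FF)<\infty$, fix $s\in I_\FF$. Solve \eqref{nls} with data of mass $e_\FF$ representing $\Gamma_k(s)u^\FF(s)$. These solutions have norm at most $\Lambda(e_\FF)$. By Step 2 and uniqueness their profile equals $u^\FF$ on $I_\FF$, so the same bound holds.

Finally, an essential frame belongs to both families. If $\EE(u^\FF)=E_c$, all other profiles vanish. Then $\|u^\FF\|_Z=A$ by Lemma \ref{lem:tight} and weak lower semicontinuity.
\end{proof}

\subsection{Compactness}

\begin{proposition}\label{prop:PS}
Let $u_k$ be maximal solutions with $\EE(u_k)\to E_c$ whose $Z$ norms on $t\ge0$ and on $t\le0$ both tend to infinity. Then $u_k(0)$ converges in $\HH$, after dilations if $p=4/n$ or $p=p^*$.
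\end{proposition}

\begin{proof}
\textbf{Step 1: a single frame.} Let $T_k(A)$ be the time at which $\|u_k\|_{Z([0,T])}$ reaches $A$. Let $A\to\infty$ in \eqref{struct} and use \eqref{lin}. For each $\varepsilon>0$ we find an essential frame with $e_\FF>E_c-\varepsilon$ whose profile is nonzero for large $A$. Since $\sum e_\FF\le E_c$, it is the same frame for all small $\varepsilon$. So $e_\FF=E_c$.

Equality in Bessel's inequality gives $u_k(0)=U(-t_k)\Gamma_k(0)\phi_\FF+o(1)$ in $\HH$. We cannot have $t_k/\lambda_k^2\to-\infty$, since $u^\FF\ne0$. If $t_k/\lambda_k^2\to\infty$, Corollary \ref{cor:ext} gives $\|U(t)u_k(0)\|_{W((-\infty,0])}\to0$. (For $p=p^*$, approximate $\phi_\FF$ by a test function. The numbers $c_h$ and $d_h$ of Lemma \ref{lem:time} are then $O(\min\{h,h^{-1}\}^{1/2})$, and each fixed $h$ is handled by \eqref{heat} and interpolation.) This contradicts Proposition \ref{prop:local}(ii).

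So we may take $t_k=0$, and we normalize $\lambda_k=1$. All other profiles vanish for large $A$, hence for every $A$. Therefore
\begin{equation}\label{clock}
\|u^\FF\|_{Z([0,T(A)])}=A,\qquad T(A):=\lim T_k(A).
\end{equation}
In particular $T(A)$ is finite and strictly increasing. It remains to show that $\FF$ is not curved.

\textbf{Step 2: curved frames do not occur.} Suppose that $\FF$ is curved. Then $p=4/n$ and $v_k\sim r_k\sim m_k^{1/2}$. Put $s_{k,j}=T_k(j^{1/q_*})$ and $s_j=\lim s_{k,j}$. Conservation of mass gives
\[
u_k(s_{k,j})=\Gamma_k(s_{k,j})u^\FF(s_j)+o(1).
\]
In this state the distributions of
\[
\frac{r}{r_k\,r_\infty(s_j)},\qquad\frac{\sqrt\LL}{v_k},\qquad\frac{\sqrt{-\Delta_Y}}{m_k}
\]
concentrate at $1$ as $k\to\infty$. This is seen by applying the squares of these operators to $\Gamma_k\psi$ with $\psi\in C_c^\infty$. Choose $k=k(j)$ so large that the concentration holds up to $1/j$, that $s_{k,j}$ and $s_{k,j+1}$ are within $1/j$ of their limits, and that $u_k$ has norm at least $j$ after the time $s_{k,j}$.

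Step 1 applies to the sequence $\tilde u_j=u_{k(j)}(s_{k(j),j}+\cdot)$. So $\tilde u_j(0)$ is a packet of an essential frame based at time zero, with scales $\tilde\lambda_j$. This is not a tip frame, since there $r/\tilde\lambda_j$ would have a limit distribution without atoms. So it is curved, and its normalized parameters satisfy $\tilde v_j\sim\tilde r_j\sim\tilde m_j^{1/2}$. Comparing the three distributions, we find
\[
\tilde\lambda_j\tilde r_j\sim r_k\,r_\infty(s_j),\qquad\tilde v_j/\tilde\lambda_j\sim v_k,\qquad\tilde m_j\sim m_k .
\]
Hence $\tilde\lambda_j\sim1$ and $r_\infty(s_j)\sim1$. The increasing sequence $s_j$ is therefore bounded, and $s_{j+1}-s_j\to0$. So $\tilde u_j$ has $Z$ norm one on an interval of length $o(\tilde\lambda_j^2)$. By \eqref{prop}, the linear evolution of $\tilde u_j(0)$ has norm $o(1)$ there. This contradicts Proposition \ref{prop:local}(ii).
\end{proof}

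Let $\mathcal C$ be the set of data with $\EE=E_c$ whose solution has infinite $Z$ norm in both time directions. It is invariant under the flow. By the definition of $E_c$ and time translation, there is a sequence as in Proposition \ref{prop:PS}. By \eqref{clock} and its time reversal, the limit of any such sequence lies in $\mathcal C$. For the same reason, the times at which the $Z$ norm reaches a given value, in either direction, are continuous on $\mathcal C$.

Thus $\mathcal C$ is nonempty, and it is compact in the intercritical range. For $p=4/n$ and $p=p^*$, the subset $\mathcal K\subset\mathcal C$ defined by $\|u\|_{Z([0,1])}=1$ is compact, and $\mathcal C$ consists of its dilates.

In these two cases take a solution in $\mathcal C$. Split its lifespan into consecutive intervals $J_i$, $i\in\mathbb Z$, of $Z$ norm one, and put $N_i=|J_i|^{-1/2}$. Continuity and compactness give $N_{i+1}\sim N_i$. They also show that the states $u(t)$, $t\in J_i$, dilated by $N_i$, form a precompact set.

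We may further arrange that $J_0=[0,1]$ and, for all $i\ge0$,
\begin{equation}\label{half}
N_i\le1\quad\text{if }p=4/n,\qquad\qquad N_i\ge1\quad\text{if }p=p^* .
\end{equation}
To do so, choose for each $m$ an index in $[-m,m]$ at which $N_i$ is largest, respectively smallest. At least $m$ indices of $[-m,m]$ lie on one side of it. Reverse time if needed, rescale that interval to $[0,1]$, and pass to a limit in $\mathcal K$.

\section{The proof of Theorems \ref{thm:main} and \ref{thm:foc}}\label{sec:rigid}

We show that the solution $u$ just constructed cannot exist.

\subsection{The case $p>4/n$}
Suppose that $u$ exists for all $t\ge0$, as it does when $p<p^*$. By compactness and \eqref{half}, the integrand in \eqref{vir2} is bounded below by a positive constant for large $R$. This is absurd on long intervals.

Otherwise $p=p^*$ and the lifespan ends at $T_+<\infty$. We argue as in \cite{KM}. Here $N_i\to\infty$, so $u(t)\rightharpoonup0$ in $\dot H^1$ as $t\to T_+$. For a cutoff $\chi$ equal to one on $[0,1]$,
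\[
\Big|\frac d{dt}\int\chi(r/R)|u|^2\Big|\lesssim\int_{r\ge R}|\nabla u|\frac{|u|}r\lesssim1 .
\]
Integrating back from $T_+$ and letting $R\to\infty$ gives $\|u(t)\|_2^2\lesssim T_+-t$. The same inequality shows that the mass is conserved. So $u=0$, a contradiction.

\subsection{The case $p=4/n$: a long-time estimate}
By \eqref{half}, $u$ exists for all $t\ge0$. Choose a smooth function $N(t)\le1$ with $N\sim N_i$ on $J_i$ and $|N'|\lesssim N^3$. We write $\oo(\mu)$ for a positive, bounded, nonincreasing function that tends to zero as $\mu\to\infty$ and does not depend on the time interval. Put
\[
P_\mu=(1+\mu^{-2}\LL)^{-1},\qquad\Theta(t)=N(t)\one_{r\le C/N(t)} .
\]
The functions $v=u(t)$ and $v=P_\mu u(t)$, dilated by $N(t)$, lie in one compact subset of $L^2$. So for each $\varepsilon>0$ there is $C=C(\varepsilon)$ such that $|v|^{4/n}$ is at most $CN\Theta$ plus a function of small norm in $L^{n/2}$. This gives
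\begin{equation}\label{split}
\big\||v|^{4/n}w\big\|_{2_*}\le\varepsilon\|w\|_{2^*}+C_\varepsilon\|\Theta(t)w\|_2 .
\end{equation}
Let $I\subset[0,\infty)$ be a union of consecutive intervals $J_i$, and put $K(I)=\sum_{J_i\subset I}N_i\sim\int_IN^3$. The double endpoint case of \eqref{str} and \eqref{split} give, on $I\cap(I-h)$,
\begin{equation}\label{lts0}
\|\delta_hu\|_S\lesssim\inf_t\|\delta_hu(t)\|_2+\big\|(\Theta+\Theta(\cdot+h))\delta_hu\big\|_{L^2L^2}.
\end{equation}

We also need local smoothing in the time variable. If $(i\partial_t-\LL)w=G$ on $J_{i-1}\cup J_i\cup J_{i+1}$ and $|h|\le cN_i^{-2}$, then
\begin{equation}\label{tsmooth}
\|\Theta\,\delta_hw\|_{L^2(J_i\times X)}\lesssim(|h|N_i^2)^{1/4}\big(\|w\|_{L^\infty L^2}+\|G\|_{L^{q_*'}}\big).
\end{equation}
To see this, rescale so that $N_i=1$ and write
\[
\delta_hw(t)=(U(h)-1)w(t)-i\int_t^{t+h}U(t+h-s)G(s)\,ds .
\]
For the first term use \eqref{smooth}, the bound $|e^{-ihx}-1|\lesssim|hx|^{1/4}$ and the Christ--Kiselev lemma. The second has $L^2(X)$ norm $\lesssim\|G\|_{L^{q_*'}([t,t+h]\times X)}$. Since $q_*'<2$, it contributes $O(|h|^{1/2}\|G\|_{L^{q_*'}})$.

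\begin{lemma}\label{lem:lts}
For $h=\mu^{-2}$ we have $\|\delta_hu\|_{S(I\cap(I-h))}\le\oo(\mu)\big(1+(K(I)/\mu)^{1/2}\big)$.
\end{lemma}

\begin{proof}
The first term in \eqref{lts0} is $\oo(\mu)$ by compactness and $N\le1$. Each $J_i$ contributes $O(N_i/\mu)$ to the square of the second. This follows from \eqref{tsmooth} if $hN_i^2\le c$, and from the mass bound otherwise. For $N_i=1$, the left side of \eqref{tsmooth} is $o(|h|^{1/4})$ for a dense set of data and forcing terms, hence uniformly on compact sets of them. The rescaled pieces of $u$ and $F(u)$ form such a set. This supplies the factor $\oo(\mu)$.
\end{proof}

Following Dodson, we distinguish two cases.

\subsection{The case $\sum_{i\ge0}N_i<\infty$}
Let $I=\bigcup_{i\ge j}J_i$ and rescale so that $K(I)=1$. Then $N\lesssim1$ on $I$. For small $h$ we can absorb $\Theta(\cdot+h)$ into $\Theta$ by enlarging $C$. Put $\mathsf b(h)=\|\Theta\,\delta_hu\|_{L^2(I\times X)}$, which is $O(h^{1/4})$ by \eqref{tsmooth}. Since $N_i\to0$, the infimum in \eqref{lts0} vanishes. Thus $\|\delta_hu\|_{S(I)}\lesssim\mathsf b(h)$.

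Apply \eqref{tsmooth} to $w=\delta_hu$. By \eqref{holder}, its forcing term is $O(\mathsf b(h))$ on each $J_i$. Summing over $i$ gives $\|\Theta\,\delta_h^2u\|_{L^2(I\times X)}\lesssim h^{1/4}\mathsf b(h)$. Since $2\delta_h=\delta_{2h}-\delta_h^2$,
\[
\mathsf b(h)\le\tfrac12\mathsf b(2h)+Ch^{1/4}\mathsf b(h).
\]
Iteration gives $\mathsf b(h)\lesssim h$. Hence $\|\partial_tu\|_2\lesssim1$ almost everywhere on $I$.

At almost every time, $\LL u=i\partial_tu-F(u)\in L^2+L^{2_*}$, so $u(t)\in H^1$. Pairing with $u$ and using \eqref{split} gives $\|u(t)\|_{\dot H^1}\lesssim1$. In the original variables this reads $\|u(t)\|_{\dot H^1}\lesssim\sum_{i\ge j}N_i$. By Proposition \ref{prop:local}(iv) the same bound holds for $u(0)$. Letting $j\to\infty$ gives $u=0$, a contradiction.

\subsection{The case $\sum_{i\ge0}N_i=\infty$}
Let $T\to\infty$ through endpoints of the $J_i$, and let $K\sim\int_0^TN^3$ be dyadic. Then $K\to\infty$. We apply \eqref{virial} to $w=P_Ku$, for which $\mathcal R=P_KF(u)-F(w)$.

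\textbf{Step 1: from time regularity to space regularity.} Fix $t\in[0,T]$. For dyadic $\mu$, and for $\mu=\infty$, put
\[
\omega_\mu=\min\{1,N(r+\mu^{-1})\}^{1/2}.
\]
These weights decrease with $\mu$, and $|\nabla\omega_\mu|\le\frac\mu2\omega_\mu$. Let $\omega$ be $1$ or $\omega_\mu^{\pm1}$. By \eqref{kernel}, $\omega P_\mu\omega^{-1}$ is uniformly bounded on $L^{2^*}$ and on $L^{2_*}$. Moreover,
\begin{align}
\|\omega P_\mu f\|_{2^*}+\mu\|\omega P_\mu f\|_2&\lesssim\mu^2\|\omega f\|_{2_*},\label{ell1}\\
\|\omega\min\{r,\mu^{-1}\}\nabla P_\mu f\|_{2^*}&\lesssim\|\omega f\|_{2^*}.\label{ell2}
\end{align}
The first follows by pairing the equation for $P_\mu f$ with $\omega^2P_\mu f$. The second follows from interior elliptic estimates on balls of radius $c\min\{r,\mu^{-1}\}$. Define
\[
\alpha_\mu=\|\omega_\mu(1-P_\mu)u\|_{2^*},\qquad\beta_\mu=\|\omega_\mu(1-P_\mu)F(u)\|_{2_*},
\]
and, with $h=\mu^{-2}$ and a large constant $C_0$,
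\[
s_\mu=\one_{\mu\ge C_0N}\Big(\|\delta_hu\|_{2^*}+\frac1h\int_0^h\|\delta_\tau u\|_{2^*}d\tau\Big)+\oo(\mu)\Big(\frac N\mu\Big)^{1/2}\|u\|_{2^*}.
\]
We have $\|u\|_{S(J_i)}\lesssim1$. So Lemma \ref{lem:lts}, applied on $[0,T]$ together with the next interval, gives
\begin{equation}\label{source}
\|s_\mu\|_{L^2(0,T)}\le\oo(\mu)\big(1+(K/\mu)^{1/2}\big).
\end{equation}

The identity $h\LL[u]_h=i\delta_hu-h[F(u)]_h$ yields
\[
(1-P_\mu)u=(1-P_\mu)(u-[u]_h)+iP_\mu\delta_hu-hP_\mu\big([F(u)]_h-F(u)\big)-hP_\mu F(u).
\]
For $\mu\ge C_0N$ the first three terms are $O(s_\mu)$ in $L^{2^*}$, because $\|\delta_\tau F(u)\|_{2_*}\lesssim\|\delta_\tau u\|_{2^*}$. For the last term we use \eqref{ell1} and
\begin{equation}\label{tele}
P_\mu=3\sum_{\mu'\le\mu}P_{\mu'/2}(1-P_{\mu'}).
\end{equation}
We obtain
\begin{equation}\label{rec1}
\alpha_\mu\lesssim s_\mu+\sum_{\mu'\le\mu}\Big(\frac{\mu'}\mu\Big)^2\beta_{\mu'},\qquad\|\Theta(1-P_\mu)u\|_2\le C_\varepsilon s_\mu .
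\end{equation}
For $\mu<C_0N$ both bounds are trivial, since then $\|u\|_{2^*}\lesssim s_\mu$.

\textbf{Step 2: a chain rule.} We claim that
\begin{equation}\label{jackson}
\|\omega_\mu(1-P_\mu)f\|_{2_*}\lesssim\mu^{-1}\|\one_{r\ge1/\mu}\,\omega_\mu\nabla f\|_{2_*}+\|\omega_\mu(1+\mu r)^{-1}f\|_{2_*}.
\end{equation}
Cut $f$ smoothly at $r\sim1/\mu$. The inner part is controlled by the last term. For the outer part $f'$, put $G=P_\mu(\omega_\mu g)$ and write
\[
\langle\omega_\mu(1-P_\mu)f',g\rangle=\mu^{-2}\big(\langle\nabla f',\nabla G\rangle+\langle Vf',G\rangle\big).
\]
Now \eqref{ell2} with $\omega=\omega_\mu^{-1}$ proves the claim.

Let $\bar\mu\le\mu$ and $v=P_{\bar\mu}u$. On the dyadic shell $r\sim R$, use \eqref{tele} to write $v$ as $P_{\min\{\bar\mu,1/R\}}u$ plus the terms with $1/R<\mu'\le\bar\mu$. By \eqref{ell2},
\begin{equation}\label{grad}
|\nabla v|+\frac{|v|}r\le g_1+\frac{g_2}r,\qquad\|\omega_\infty g_1\|_{2^*}\lesssim\sum_{\mu'\le\bar\mu}\mu'\alpha_{\mu'} .
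\end{equation}
Here $g_2$ has $L^{2^*}$ norm $O(\|u\|_{2^*})$ on every dyadic shell and on $\{r\le1/\bar\mu\}$. Insert this into \eqref{jackson} with $f=F(v)$. The contribution of $g_2$ and of $\{r\le1/\mu\}$ is
\[
\lesssim\Big(\frac N\mu\Big)^{1/2}\|u\|_{2^*}\sum_{R\ge1/\mu}(\mu R)^{-1/2}\|v\|^{4/n}_{L^2(r\le2R)} .
\]
The sum is $\oo(\mu)$, by compactness and $N\le1$. Therefore
\begin{equation}\label{chain}
\|\omega_\mu(1-P_\mu)F(P_{\bar\mu}u)\|_{2_*}\lesssim\sum_{\mu'\le\bar\mu}\frac{\mu'}\mu\alpha_{\mu'}+s_\mu .
\end{equation}
Take $\bar\mu=\varepsilon\mu$, and estimate $F(u)-F(P_{\varepsilon\mu}u)$ by \eqref{split} and \eqref{rec1}. This gives
\begin{equation}\label{rec2}
\beta_\mu\lesssim\sum_{\mu'\le\varepsilon\mu}\frac{\mu'}\mu\alpha_{\mu'}+\varepsilon\alpha_{\varepsilon\mu}+s_\mu+C_\varepsilon s_{\varepsilon\mu}.
\end{equation}

Put $\varpi(\mu)=(K/\mu)^{3/4}+(\mu/K)^{1/4}$ and $\mathsf A=\sup_\mu\|\alpha_\mu\|_{L^2(0,T)}/\varpi(\mu)$, which is finite. By \eqref{source}, $\sup_\mu\|s_\mu\|_{L^2}/\varpi(\mu)\to0$ as $K\to\infty$. So \eqref{rec1} and \eqref{rec2} give $\mathsf A\lesssim\varepsilon^{1/4}\mathsf A+C_\varepsilon\,o(1)$, and hence $\mathsf A=o(1)$. Since $\mathcal R=P_K(F(u)-F(w))-(1-P_K)F(w)$, estimate \eqref{chain} now yields
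\begin{equation}\label{err}
\|\omega_K\mathcal R\|_{L^2((0,T);L^{2_*})}=o(1).
\end{equation}

\textbf{Step 3: a slowly varying scale.} This step replaces the smoothing algorithm of \cite{D2}. Use the variable $s=\int_0^tN^2$, and extend $N$ as a constant to $s<0$. Then $\log N$ is Lipschitz in $s$. For $m\ge1$ put
\[
\tilde N(s)=\sup_{I\ni s,\ |I|=m}\ \inf_IN .
\]
Then $\log\tilde N$ has the same Lipschitz constant, and $e^{-Cm}N\le\tilde N\le N$. The set $\{\tilde N>y\}$ is the union of the components of $\{N>y\}$ of length greater than $m$. In particular $\tilde N$ is locally constant where $\tilde N<N$. With the coarea formula we get, in the variable $t$,
\begin{equation}\label{slow}
|\tilde N'|\lesssim\tilde N^3,\qquad\int_0^T|\tilde N'|\,dt\le\frac2m\tilde K+2,\qquad\tilde K:=\int_0^T\tilde NN^2dt\gtrsim e^{-Cm}K .
\end{equation}

\textbf{Step 4: the virial argument.} Let $\ell=R/\tilde N$ with $R$ large, and let $\zeta=\zeta_0(r/\ell)$. Here $\zeta_0$ is smooth and nondecreasing, $\zeta_0(x)=x$ on $[0,1]$, and $\zeta_0$ is constant on $[2,\infty)$. By compactness and $N\le1$,
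\[
|\MM|\lesssim\|\nabla P_Ku\|_2=o(K).
\]
We have $|\mathcal Aw|\lesssim\omega_\infty^2(|\nabla w|+|w|/r)$. So \eqref{grad} gives
\[
\|\omega_K^{-1}\mathcal Aw\|_{2^*}\lesssim\sum_{\mu\le K}\mu\alpha_\mu+(NK)^{1/2}\|u\|_{2^*},
\]
which is $O(K)$ in $L^2(0,T)$. By \eqref{err}, $\int_0^T|\langle\mathcal R,\mathcal Aw\rangle|\,dt=o(K)$.

Let $\chi$ be a cutoff to $r\le\ell$ that equals one for $r\le\ell/2$. The first three terms of \eqref{virial} are at least
\[
\frac4\ell E(\chi w)+2\int\Big(\zeta_r-\frac{\chi^2}\ell\Big)|\partial_rw|^2-\frac C{\ell^3}-\frac C\ell\int_{r\ge\ell/2}|w|^{q_*}.
\]
We have $E(\chi w)\gtrsim\|\chi w\|_{\dot H^1}^2$; for $\gamma=-1$ this uses \eqref{GN} and $E_c<M_*$. By Hardy's inequality and compactness, $\|\chi w\|_{\dot H^1}\gtrsim N$ when $R$ and $K$ are large. So the expression above controls $cN^2/\ell+c\int\zeta_r|\partial_rw|^2$, up to errors of the two displayed kinds.

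Since $\zeta_t=-(\ell'/\ell)r\zeta_r$, the term with $\zeta_t$ is at most $c\int\zeta_r|\partial_rw|^2+C\ell'^2/\ell$. By \eqref{slow}, $\ell'^2/\ell\lesssim R|\tilde N'|$. Finally, compactness gives $\int_{J_i}\int_{r\ge\ell/2}|w|^{q_*}\le\oo(R)$, uniformly in $i$ and $K$. Integrating \eqref{virial} over $[0,T]$, we obtain
\[
\frac{\tilde K}R\Big(c-\frac C{R^2}-\oo(R)-\frac{CR^2}m\Big)\le CR+o(K).
\]
Choose $R$ large, then $m$ large, and let $K\to\infty$. This contradicts \eqref{slow}.

The minimal counterexample is now excluded in every case. This proves Theorem \ref{thm:main} and the first part of Theorem \ref{thm:foc}.

\subsection{Sharpness of the threshold}
Let $\gamma=-1$, $p=4/n$ and $M>M_*$. Since $M_*$ is optimal in \eqref{GN}, there is $f\in C_c^\infty(X)$ with $\|f\|_2^2<M$ and $E(f)<0$. Suppose that its solution $u$ exists for all $t\ge0$ and scatters. Then $\|u\|_{Z([0,\infty))}<\infty$ by Proposition \ref{prop:local}(ii).

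Let $u_j$ be the solution with datum $f$ and the truncated nonlinearity $F_j$, where $j\ge\|f\|_\infty$. By \eqref{holder}, $u_j\to u$ in $Z$ on bounded intervals. Conservation of the energy of $u_j$ gives $\|u_j(t)\|_{q_*}^{q_*}\ge q_*|E(f)|$ for all $t$. So $\|u\|_{Z([0,T])}^{q_*}\ge q_*|E(f)|\,T$ for every $T$, a contradiction. This completes the proof of Theorem \ref{thm:foc}.\qed

\end{document}
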